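# Asymptotics for the Joint Counting Probabilities of the Sine Kernel on Several Intervals

Claude

*Autonomous unpublished manuscript*

## I. Introduction

The kernel
$$K_0(x,y)=\frac{\sin(x-y)}{\pi(x-y)}$$
defines the sine process, which describes the eigenvalues in the bulk of a large random Hermitian matrix. Fix points $x_0^0<\dots<x_M^0$, set $x_j=sx_j^0$, and let $N_j$ be the number of points of the process in $J_j=(x_{j-1},x_j)$. We are interested in the behavior as $s\to\infty$ of
$$E(n)=\operatorname{Prob}(N_1=n_1,\dots,N_M=n_M).$$
If $V=v_j$ on $J_j$ and $V=0$ elsewhere, and $w=e^{-V}$, the generating function of these probabilities is the Fredholm determinant
$$D(v)=\sum_nE(n)\,e^{-v\cdot n}=\det\big(I-K_0(1-w)\big).\tag{1}$$

We shall use three classical results for one interval, of length $2R\to\infty$. The first is Dyson's formula [10], proved by Krasovsky [20] and Ehrhardt [12],
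$$E(0)\sim2^{1/12}e^{3\zeta'(-1)}R^{-1/4}e^{-R^2/2}.\tag{2}$$
The second is Fuchs's formula [16] for the eigenvalues $\lambda_0>\lambda_1>\cdots$ of $K_0$ on the interval: for fixed $l$,
$$1-\lambda_l\sim4\sqrt\pi\,8^lR^{\,l+1/2}e^{-2R}/l!.\tag{3}$$
The third, due to Basor and Widom [3], is that for fixed $v=2\pi y>0$,
$$D(v)\sim e^{-2Rv/\pi}(4R)^{2y^2}|\mathcal G(1+iy)|^4,\tag{4}$$
where $\mathcal G$ is the Barnes function.

Much else is known for one interval. The asymptotics of $E(n)$ for fixed $n$ were found in [2], and a local central limit theorem in [15]. For $n$ proportional to $s$ there are Coulomb fluid calculations [11, 14] and a large deviation principle [17]. Bothner, Deift, Its and Krasovsky [6] described the transition from (4) to (2), and slowly growing negative $v$ is treated in [1].

For a union of $m$ intervals, Widom [22] found the asymptotics of the logarithmic derivative of the probability that it is empty. He also found those of $\operatorname{tr}K_0(I-K_0)^{-1}$, the ratio of the probabilities of one point and of none. Deift, Its and Zhou [9] expressed the oscillations of the first quantity through a theta function. Fahs and Krasovsky [13] found the constant factor for $m=2$ and proposed a formula for every $m$. Charlier [7] treated (1) for fixed $v$ with at most one $v_j$ infinite.

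Here we find the asymptotics of $E(n)$ itself, constant factor included, for any number of intervals. One formula covers intervals that are empty, sparse, typically filled or overcrowded, and it is uniform in the transitions between these cases.

The formula is built from a conformal map. Given *widths* $\nu_j\ge0$ and real *heights* $v_j$, take the step function equal to $v_j/2$ on consecutive intervals of lengths $\pi\nu_j$, starting at $0$, and equal to zero elsewhere. The region above its graph is a *staircase*. A step of width zero that is higher than both its neighbors is a slit. Put
$$v_0=v_{M+1}=0,\qquad \sigma_j=v_{j+1}-v_j\quad(0\le j\le M).$$
Let $G(z)=z+\text{const}-a/z+\cdots$ map the upper half-plane onto the staircase. If $x_j$ and $e_j$ are the preimages of the foot and the top of the $j$'th vertical side, the Schwarz–Christoffel formula reads
$$G'(z)^2=\prod_{j=0}^M\frac{z-e_j}{z-x_j}.\tag{5}$$
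We shall see that each $\nu$ determines heights $v=v(\nu)$ for which these $x_j$ are our given points. The interval between $x_j$ and $e_j$ is the $j$'th *gap*. The preimages $\Sigma_0,\dots,\Sigma_{M+1}$ of the horizontal sides are the *bands*.

Let $p,p'$ run over the end-points of the gaps, with $\epsilon_p=1$ at left ends and $\epsilon_p=-1$ at right ends. Define $d(p)$ by $|G'(z)|\sim d(p)|z-p|^{\pm1/2}$ as $z\to p$, and set
$$\tau=\prod_{p<p'}|p-p'|^{\epsilon_p\epsilon_{p'}/8}\ \prod_{j=0}^M\frac{(|\sigma_j|/\pi)^{1/6}}{d(x_j)^{1/8}\,d(e_j)^{1/24}}\ \prod_{j=1}^M\nu_j^{1/12}.\tag{6}$$
By (5), the factors belonging to a gap that closes between two bands have a product tending to $1$. For a band that shrinks to the tip of a slit the corresponding limit is $2^{-1/4}$. In these cases $\tau$ is defined by continuity. Next, with $y=\sigma/2\pi$, let
$$\alpha(\sigma)=|\mathcal G(1+iy)|^2\,|y|^{y^2}e^{-3y^2/2},\qquad
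\beta(\nu)=\frac{\mathcal G(1+\nu)\,e^{3\nu^2/4-\zeta'(-1)}}{(2\pi)^{\nu/2}\,\nu^{\nu^2/2}}.\tag{7}$$
At infinity $\alpha(\sigma)\sim e^{2\zeta'(-1)}|y|^{-1/6}$ and $\beta(\nu)\sim\nu^{-1/12}$. Define
$$\mathcal I(\nu)=a-\tfrac12v\cdot\nu,\qquad
\mathcal M(\nu)=e^{-\mathcal I(\nu)}\,\tau\prod_{j=0}^M\alpha(\sigma_j)\prod_{j=1}^M\beta(\nu_j).\tag{8}$$
Finally, for $\xi\in\mathbf R^M$, with $\xi_0=\xi_{M+1}=0$, let
$$\Gamma(\xi)=\frac1{4\pi}\inf_f\int_{\mathbf C}|\nabla f|^2,\qquad
Q(k)=\sup_\xi\,\big(2k\cdot\xi-\Gamma(\xi)\big),\qquad
\theta(\nu)=\sum_{k\in\mathbf Z^M}e^{-Q(k)/2}.\tag{9}$$
Here $f$ must equal $\xi_j$ on the part of $\Sigma_j$ at distance at least $1$ from $x_0,\dots,x_M$. Thus $\Gamma$ is a capacitance matrix, $Q$ is its inverse, and $\theta$ is a hyperelliptic theta constant.

Call $\nu$ *regular* if $v_j>\max(v_{j-1},v_{j+1})$ whenever $\nu_j=0$. The regular vectors for $s=1$ form a relatively open subset $\mathcal R$ of $[0,\infty)^M$, which contains $(0,\infty)^M$. Our main result is that, *as $s\to\infty$,*
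$$E(n)=\frac{\mathcal M(n)}{\theta(n)}\,(1+o(1))\tag{10}$$
*uniformly for $n/s$ in compact subsets of $\mathcal R$.*

One may also prescribe only some of the numbers. *Let $S\subset\{1,\dots,M\}$, let $\nu_j$ be an integer for $j\in S$, and let $v=v(\nu)$. Then*
$$\mathbf E\big[e^{-v\cdot(N-\nu)};\ N_j=\nu_j\ (j\in S)\big]
=\frac{\mathcal M(\nu)}{\theta(\nu)}\sum_{\substack{n\in\mathbf Z^M\\ n_j=\nu_j\ (j\in S)}}e^{-Q(n-\nu)/2}\ (1+o(1)),\tag{11}$$
*uniformly for $\nu/s$ in compact subsets of $\mathcal R$ on which the coordinates outside $S$ are positive.*

With $S$ empty, (11) gives the determinant (1) for $v_j$ of either sign and of any size up to order $s$.

The setting of [22] is $M=2m-1$, with $S$ the odd indices and $v_j=0$ for even $j$. We check at the end of the paper that (11) then gives the probability of exactly $n_j$ points in each of the $m$ intervals, uniformly in the whole range $0\le n_j\le|J_j|/\pi$. The two quantities studied in [22] involve only $\sum n_j\le1$. When all these $n_j$ vanish, $G'(z)=\mathsf p(z)\prod(z-x_j)^{-1/2}$ with a polynomial $\mathsf p$, and (6)–(8) give
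$$\mathcal M\sim\big(2^{1/12}e^{3\zeta'(-1)}\big)^m\,e^{-a}\prod_{\substack{j<l\\ l-j\ \rm even}}(x_l-x_j)^{1/4}\ \prod_j|\mathsf p(x_j)|^{-1/8}.\tag{12}$$
This case of (11) is the formula proposed in [13], with error $o(1)$. We obtain no rate for the errors, and we do not treat the irregular boundary points.

The proof begins with those $v$ for which all the widths are integers. For these we show that, with the same uniformity as in (10),
$$D(v(n))=e^{-v(n)\cdot n}\,\mathcal M(n)\,(1+o(1)).\tag{13}$$
In this case $e^{-iG}$ is single-valued off the bands and no theta function appears. We lower the heights while keeping the widths fixed. The derivative along this deformation requires only a first approximation to a reproducing kernel. We get it by the device of [22]: find a function which reproduces exactly, and approximate it by an entire function. Formula (13) gives the Laplace transform of $E$ on a discrete set only, but Wiener's lemma shows that this suffices.

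Other ideas are borrowed as well. The function $\mathcal I$ is the Coulomb fluid energy of [11, 14], and the factor $\alpha$ occurs in [6]. Identity (19) is a loop equation as in [19], and a form of the isomonodromy relations of [18]. The exponents in (6) are those of the genus one free energy of matrix models [8]. Fixing the filling numbers and then summing over them is the approach of [4, 5] to matrix models with several cuts.

## II. The Staircase Map

Extend $u=\operatorname{Im}G$ evenly to the lower half-plane. Write $h=u-|\operatorname{Im}z|$, $\Sigma=\bigcup\Sigma_j$, $\Omega=\mathbf C\setminus\Sigma$ and $d\mu=\pi^{-1}\operatorname{Re}G'\,dx$. Then $\mu$ lives on $\Sigma$ and $\mu(J_j)=\nu_j$. Each gap lies on the side of $x_j$ where $V$ is larger, so $2u\le V$ on $\mathbf R$, with equality on $\Sigma$.

**Lemma 1.** For given $x_j$ and $\nu\in(0,\infty)^M$ there is exactly one $v(\nu)$. It extends continuously to $[0,\infty)^M$, as does $G$. The function $\mathcal I$ is strictly convex, and $\nabla\mathcal I=-v$.

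**Proof.** We have $\Delta h=2\pi\mu-2\,dx$, and $a=\pi^{-1}\int u\,dx$ by Poisson's formula. Hence
$$\mathcal I=\|h\|^2:=\frac1{2\pi}\int_{\mathbf C}|\nabla h|^2.$$
For a second staircase with the same $x_j$,
$$\tilde{\mathcal I}-\mathcal I-\|\tilde h-h\|^2=-2\int u\,d(\tilde\mu-\mu)\ \ge\ -v\cdot(\tilde\nu-\nu).\tag{14}$$
Adding the inequality with the roles reversed shows that $\nu$ determines $u$, and so determines $v_j=\max_{\bar J_j}2u$.

For fixed $\nu$ the continuous map $v\mapsto(\log|J_j|)$ is therefore injective. It is also proper. Indeed $u\le\operatorname{Im}\sqrt{(z-x_0)(z-x_M)}$ by the maximum principle, so $v_j\le x_M-x_0$. And if $\min v_j\to-\infty$, the lowest step lies at the bottom of a deep well of bounded width, so the length of its preimage $J_j$ tends to zero. By invariance of domain the map is onto.

These bounds are uniform for bounded $\nu$. So as $\nu$ approaches the boundary we can pass to subsequential limits in (5). The limits satisfy (14) and hence are unique. The last assertion also follows from (14). $\square$

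Through Section V, except in Lemma 8, the staircase is given and determines the $x_j$. Fix $\kappa\ge1$ and let $0<t\le\kappa s$. A step is *broad* if $\nu_j\ge s/\kappa$; the two infinite steps count as broad. A staircase is *admissible at scale $t$* if

- its widths are integers not exceeding $\kappa s$;
- all $|\sigma_j|\le\kappa t$;
- every step which is not broad has $\sigma_{j-1}\ge t/\kappa$ and $\sigma_j\le-t/\kappa$.

Constants, including those in $\lesssim$ and $\asymp$, depend only on $\kappa$ and $M$ unless we say otherwise. A point with $\sigma_j=0$ separates two broad steps and can be erased, which changes $\mathcal M$ by a factor $1+o(1)$. So we assume all $\sigma_j\ne0$.

Let $g_j$ be the length of the $j$'th gap, $z_j$ its midpoint, and $L_j$ the vertical line through $z_j$, directed upward. Let $\delta(z)$ be the distance from $z$ to the nearest end-point of a gap. Set
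$$\gamma(z)=\Big(-\prod_p(z-p)^{\epsilon_p}\Big)^{1/4}.$$
With the principal root this is analytic in $\Omega$. In the upper half-plane $4\arg\gamma/\pi$ is the harmonic measure of $\Sigma$.

**Lemma 2.** For an admissible staircase $g_j\asymp|\sigma_j|$, and $g_j\lesssim|x_l-x_j|$ for $l\ne j$. Also $|G'|\asymp1$ on $L_j$, and everywhere
$$|\gamma|^{\pm4}+|G'|^2\lesssim1+t/\delta,\qquad|G'|\gtrsim\delta/(\delta+t).\tag{15}$$
If $p$ is an end-point of a band of positive length and $y>0$, then $\operatorname{Re}G'\gtrsim|G'|$ at $p+iy$. Moreover
$$u(p+iy)-u(p)\gtrsim\frac{y^2}{t+y},\qquad V(x)-2u(x)\gtrsim\frac{(x-e_j)^2}{t}\ \text{ in the $j$'th gap}.\tag{16}$$

**Proof.** The length of the preimage of a side is $\lim\pi y\,\omega(iy)$, where $\omega$ is the harmonic measure of the side. Comparison with a half-plane minus a half-disc shows that the finite sides have preimages of total length $\lesssim s$. Comparison with a half-plane having one rectangular well shows that broad bands have length $\gtrsim s$.

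Two adjacent steps cannot both fail to be broad. So the gaps fall into groups at mutual distance $\gtrsim s$, each group a single gap or the pair flanking a step which is not broad. Near one group, the factors in (5) from the others are $\asymp1$.

For a single gap, integrating (5) gives $|\sigma_j|\asymp g_j$. For a pair it gives $|\sigma|\asymp g$ for the longer gap and $|\sigma|\lesssim g$ for the shorter, so both lengths are $\asymp t$. The assertions up to (15) can now be read off from the products.

Next, $2\arg G'/\pi$ is the harmonic measure of the rising gaps minus that of the falling gaps. For each of the two kinds there is an interval of length $\gtrsim s$, with $p$ as an end-point, which contains no gap of that kind. It has harmonic measure $\gtrsim1$ at $p+iy$ when $y\le s$, and the infinite bands do when $y\ge s$. Thus $|\arg G'|\le\pi/2-c$. Integrating the lower bound in (15) gives (16). $\square$

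Since the widths are integers, $B=e^{-iG}$ is real on the gaps. It extends by reflection to a single-valued function in $\Omega$, with $|B|=e^u$. Its boundary values on $\Sigma$ satisfy $wB_+B_-=1$.

By the *strip* of a band we mean the set of $z$ with real part in that band. Define $q=e^{v_j}B^{-2}$ in the strip of $\Sigma_j$, and $q=0$ outside the strips. Then $|q|\le1$, and $q=1$ at the ends of the bands. Let $\mathcal L$ be the union of the vertical lines bounding the strips of positive width.

**Lemma 3.** There is an entire function $\Lambda$ with $|\Lambda|\lesssim|B|$ everywhere and $|\Lambda|\asymp|B|$ on $\mathcal L$.

**Proof.** The function $B(1+q)$ has no jump across $\mathbf R$. Multiply it by the exponential of the Cauchy integrals of $\pm\log(1+q)$ over the lines of $\mathcal L$, with signs chosen to cancel the remaining jumps. It suffices to show that $|1+q|\gtrsim1$ on $\mathcal L$ and that these integrals are bounded.

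For $y>0$ we have $q(p+iy)=\exp2i(G(p+iy)-G(p))$. By Lemma 2 the difference lies in a fixed sector strictly inside the upper half-plane, so $|1+q|\gtrsim1$. With $m(y)=y|G'(p+iy)|$, the same fact gives
$$|y\,\partial_y\log(1+q)|\lesssim m\,e^{-cm}.$$

Unless $x_j$ is the point among $x_0,\dots,x_M$ nearest to $p$, we have $|p-e_j|\lesssim|p-x_j|$. Then the modulus of the $j$'th factor in (5) is increasing in $y$, up to a constant. Hence $m(y')/m(y)\gtrsim(y'/y)^{1/2}$ for $y'>y$.

Choose $y_0$ with $m(y_0)=1$. As a function of $y/y_0$, $\log(1+q)$ is then uniformly Hölder of order $\frac12$ and is $O(|y/y_0|^{-1/2})$ at infinity. So its Cauchy integral is bounded. $\square$

## III. The Reproducing Kernel and a Differential Identity

Let $\mathcal E$ be the space of entire functions of exponential type at most $1$ which belong to $L_2(\mathbf R)$. Let $K$ be its reproducing kernel for the weight $w$, so that $g(z)=\int K(z,x)g(x)w(x)\,dx$. The projection $P$ of $L_2(\mathbf R)$ onto $\sqrt w\,\mathcal E$ has kernel $\sqrt wK\sqrt w$.

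We write $\mathbf P_v$ for the sine process reweighted by $e^{-v\cdot N}/D(v)$. By (1) it is determinantal with kernel $P$. Also $\delta\log D=\int K(x,x)\,\delta w\,dx$, so
$$\frac{\partial\log D}{\partial v_j}=-\int_{J_j}P(x,x)\,dx,\qquad
H_j:=\frac{\partial\log D}{\partial x_j}=(e^{-v_j}-e^{-v_{j+1}})K(x_j,x_j).\tag{17}$$
Translation invariance gives $\sum H_j=0$.

For $z$ with $\eta=\operatorname{Im}z\neq0$, put
$$r(x)=\frac1{z-x},\qquad b(x)=\frac{x-\bar z}{x-z}=1-2i\eta\,r(x),\qquad
\varphi(x)=\frac{\sqrt{w(x)}\,K(x,\bar z)}{K(z,\bar z)^{1/2}}.$$
The last is a unit vector. Define
$$W(z)=\int K(z,x)\,r(x)\,w(x)\,dx,\qquad C(z)=\frac12\iint(r(x)-r(y))^2P(x,y)^2\,dx\,dy.$$
These will be compared with $W_0=B'/B$ and $C_0=(\gamma'/\gamma)^2$. We write
$$F=W-W_0,\qquad \tilde K(\zeta,z)=K(\zeta,\bar z)\big/\big(B(\zeta)\overline{B(z)}\big).$$

**Lemma 4.** We have
$$F=\frac{\partial_1\tilde K(z,z)}{\tilde K(z,z)}+\int r|\varphi|^2,\qquad
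4\eta^2C=\Big(\int b|\varphi|^2\Big)^2-\int\bar\varphi^2\int b^2\varphi^2,\tag{18}$$
$$T:=W^2+C=-1+\sum_j\frac{H_j}{z-x_j}.\tag{19}$$
In particular $|C|\le1/(2\eta^2)$. With constants depending only on $\max|v_j|$, we have $F=O(1/|\eta|)$ for $|\eta|\ge1$ and $W=O(\log(2/|\eta|))$ for $|\eta|\le1$.

**Proof.** For $f\in\mathcal E$, reproducing $(f(x)-f(z))/(x-z)$ at $z$ gives
$$f(z)W(z)=f'(z)+\int K(z,x)f(x)\,r(x)\,w(x)\,dx.\tag{20}$$
The choice $f=K(\cdot,\bar z)$ yields the first formula in (18). Multiplication by $b$ maps the functions of $\mathcal E$ vanishing at $z$ isometrically onto those vanishing at $\bar z$. Equating the kernels of the resulting projections gives
$$2i\eta\,(r(x)-r(y))\,P(x,y)=\bar\varphi(x)\,(b\varphi)(y)-(b\varphi)(x)\,\bar\varphi(y).\tag{21}$$
Squaring and integrating yields the second formula.

For bounded heights, $K(z,\bar z)\asymp\sinh(2\eta)/\eta$ and $|B|\asymp e^{|\eta|}$. So for $|\eta|\ge1$ we have $\tilde K(z,z)\asymp1/|\eta|$, and $\tilde K(\zeta,z)=O(1/|\eta|)$ when $|\zeta-z|\le|\eta|/2$. Cauchy's inequality now bounds $F$. For $|\eta|\le1$, $K(z,\cdot)$ is bounded in $L_2$ and $L_\infty$, and this bounds $W$.

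For (19), write
$$C=\int r(x)^2P(x,x)\,dx-\iint r(x)r(y)P(x,y)^2\,dx\,dy.$$
At a real point other than the $x_j$, let $W_*$ be the mean of the two limits of $W$. By Plemelj's formula $W^2$ jumps by $-4\pi iP(x,x)W_*$. The first term of $C$ jumps by $2\pi i\frac d{dx}P(x,x)$. By (20) with $f=K(x,\cdot)$, the second term, with its sign, jumps by $4\pi iP(x,x)W_*-2\pi i\frac d{dx}P(x,x)$. So $T$ has no jump.

Integrating the first term by parts shows that $T=H_j/(z-x_j)+O(\log^2|z-x_j|)$ near $x_j$. After the poles are subtracted, what remains is entire and $O(1+\eta^{-2})$, hence constant. The constant is $\lim W_0^2=-1$. $\square$

Define
$$Z_j=\int_{x_j}^{z_j}P(x,x)\,dx+\frac1{4\pi i}\int_{L_j}\frac{F^2+C}{W_0}\,dz,\qquad
Z_j^0=\frac1{4\pi i}\int_{L_j}\frac{C_0}{W_0}\,dz.$$

**Lemma 5.** Let the heights of an admissible staircase vary smoothly, with the widths fixed. Denoting the derivative by a dot,
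$$(\log D+\mathcal I+v\cdot\nu)^{\textstyle\cdot}=-\sum_j\dot\sigma_jZ_j,\qquad
(\log\tau)^{\textstyle\cdot}=-\sum_j\dot\sigma_j\Big(Z_j^0-\frac1{6\sigma_j}\Big).\tag{22}$$

**Remark.** No term linear in $F$ appears in $Z_j$. This is the purpose of fixing the widths.

**Proof.** The Schwarz–Christoffel parameters vary smoothly. Set
$$Y=-\dot B/B',\qquad Y_l=Y+\dot v_l/(2W_0).$$
Since $B_+B_-=e^{v_l}$ on $\Sigma_l$, the function $Y_l$ has no jump there. Near an end-point $p$ of $\Sigma_l$ we have $\log(\pm B)-v_l/2=\pm\zeta^{1/2}$ or $\pm\zeta^{3/2}$, where $\zeta$ is a conformal coordinate vanishing at $p$. So $Y_l=-\dot\zeta/\zeta'$ is analytic at $p$, and
$$Y_l(p)=\dot p,\qquad Y_l'(p)=-(\log|\zeta'(p)|)^{\textstyle\cdot}.$$
Here $|\zeta'(p)|$ is a constant times $d(x_j)^2$ or $d(e_j)^{2/3}$. At the tip of a slit $Y_l$ is analytic too, because $\dot B/B-\dot v_l/2$ vanishes there. Finally $Y$ is analytic at infinity.

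Let $f$ be rational, with poles only at the points $p$. At each $p$ use the $Y_l$ of the band containing it. Cauchy's theorem gives
$$\sum_p\operatorname{res}_p(Y_lf)=\sum_{l=1}^M\frac{\dot v_l}{4\pi i}\oint_l\frac f{W_0}\,dz+\frac1{2\pi i}\oint_\infty Yf\,dz.\tag{23}$$
Here $\oint_l$ surrounds $\Sigma_l$, crossing $\mathbf R$ at $z_{l-1}$ and $z_l$. The last integral is over a large circle, and vanishes if $f=O(z^{-2})$. For integrands which are $O(\eta^{-2})$ we may replace $\sum\dot v_l\oint_l$ by $-\sum\dot\sigma_j\int_{L_j}$.

Take first $f=C_0=\frac1{16}\big(\sum\epsilon_p/(z-p)\big)^2$. The residue at $p$ is
$$\frac{Y_l'(p)}{16}+\frac{\dot p}8\sum_{p'\ne p}\frac{\epsilon_p\epsilon_{p'}}{p-p'}.$$
Comparison with (6) gives the second identity.

Next take $f=W_0^2=-1+\sum H_j^0/(z-x_j)$. Since $\oint_lW_0\,dz=2\pi i\nu_l$, and $Yf=\dot GG'$ near infinity, we get
$$\sum H_j^0\dot x_j=\tfrac12\dot v\cdot\nu-\dot a=-\dot{\mathcal I}.$$

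Finally take $f=T-W_0^2=2W_0F+F^2+C$. The left side of (23) is then $\sum H_j\dot x_j+\dot{\mathcal I}$. On the right,
$$\frac1{4\pi i}\oint_l\frac{T-W_0^2}{W_0}\,dz=\int_{z_{l-1}}^{z_l}P(x,x)\,dx-\nu_l+\frac1{4\pi i}\oint_l\frac{F^2+C}{W_0}\,dz.\tag{24}$$
Combining these with (17) gives the first identity. $\square$

## IV. Asymptotics of the Kernel

The Szegő kernel of $\Omega$ and its companion are
$$k(x,z)=\frac{\gamma(x)/\gamma(\bar z)-\gamma(\bar z)/\gamma(x)}{4\pi(x-\bar z)},\qquad
k^\dagger(x,z)=\frac{\gamma(x)/\gamma(z)+\gamma(z)/\gamma(x)}{4\pi i(x-z)}.$$
On $\Sigma$ we have $\arg\gamma_\pm=\pm\pi/4$, and so
$$\overline{k_\pm(x,z)}=\pm k^\dagger_\pm(x,z),\qquad k_\mp(x,z)=\pm k_\pm^\dagger(x,\bar z).\tag{25}$$
Write $\oint\cdots|dx|$ for integration over both sides of $\Sigma$. By (25) and the residue theorem, $\oint f\,\overline{k(\cdot,z)}\,|dx|=f(z)$ whenever $f$ is analytic in $\Omega$ and belongs to $H_2$ of both half-planes.

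Define
$$\psi_z=\sqrt w\,\big(B_+k_+(\cdot,z)+B_-k_-(\cdot,z)\big)\ \text{ on }\Sigma,\qquad\psi_z=0\ \text{ on the gaps}.$$
Taking $f=g/B$ shows that $\langle\sqrt w\,g,\psi_z\rangle=g(z)/B(z)$ for $g\in\mathcal E$. Therefore $\varphi$ is a multiple of $P\psi_z$, and
$$\tilde K(\zeta,z)=\langle P\psi_z,\psi_\zeta\rangle,\qquad
\tilde K(z,z)\le2k(z,z)=\frac{\sin(2\arg\gamma(z))}{2\pi\eta}.\tag{26}$$

In the next two lemmas $t$ is large, $\varepsilon=t^{-1/8}$, and $j$ is an index with $|\sigma_j|\ge t/\kappa$. Let $U$ be the region $|\operatorname{Re}z-z_j|\le g_j/4$. In $U$ we have $|\gamma|\asymp1$. The description of $\arg\gamma$ as a harmonic measure shows that $k(z,z)\asymp1/(t+|\eta|)$ there.

**Lemma 6.** For $z,\zeta\in U$ and $l=0,1,2$,
$$\|\psi_z-P\psi_z\|^2\lesssim\varepsilon^2k(z,z),$$
$$\int b^l\psi_z\overline{\psi_\zeta}=\oint b^l\,k(\cdot,z)\overline{k(\cdot,\zeta)}\,|dx|+O\big(\varepsilon^2\sqrt{k(z,z)k(\zeta,\zeta)}\big),$$
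$$\int b^l\psi_z^2=2\int_\Sigma b^l\,k_+(\cdot,z)\,k_-(\cdot,z)\,dx+O(\varepsilon^2k(z,z)).$$

**Proof.** The functions $k_\pm$ and their conjugates continue from each band into its strip. There they are bounded by a constant times
$$k^*(x)=\frac{|\gamma(x)|+|\gamma(x)|^{-1}}{\min(|x-z|,|x-\bar z|)}.$$
At a point of $\mathcal L$ with imaginary part $\pm y$, the denominator is $\gtrsim t+|y-|\eta||$, and $|b|\lesssim1+y/t$. So by (15) and (16),
$$\frac1{k(z,z)}\int_{\mathcal L}\Big(1+\frac yt\Big)^2|q|\,k^{*2}\,|dx|
\lesssim\int_0^\infty\Big(1+\frac yt\Big)^3\Big(1+\sqrt{\frac ty}\Big)e^{-cy^2/(t+y)}\frac{dy}t\lesssim\varepsilon^2.\tag{27}$$

Multiply out the integrands in the last two assertions. Apart from the stated main terms, every term contains $q_+$ or $q_-$. Push its path into the upper or lower half of the strip, respectively, until it lies on $\mathcal L$. No pole is crossed, since $U$ misses the strips. Schwarz's inequality and (27) give the two estimates.

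For the first assertion, let $k^\sharp$ be the continuation of $k_-$ in the upper halves of the strips and of $k_+$ in the lower halves. The function $f_0=B(k+qk^\sharp)$ has no jump across $\mathbf R$, and $\sqrt wf_0=\psi_z$ on $\Sigma$.

On the gaps, $|k(x,z)|^2\lesssim k(z,z)\,t^{-1}(1+\sqrt{t/\delta})$. Near $U$ this follows from $|k(x,z)|^2\le k(x,x)k(z,z)$, and elsewhere from the bound by $k^*$. So (16) gives
$$\int_{\rm gaps}w|f_0|^2=\int_{\rm gaps}|k|^2e^{2u-V}\lesssim\varepsilon^2k(z,z).$$

The jumps of $f_0$ across $\mathcal L$ are $\pm Bqk^\sharp$. We remove them by setting
$$f(x)=f_0(x)-\frac{\Lambda(x)}{2\pi i}\int_{\mathcal L}\frac{\pm(Bqk^\sharp)(x')}{\Lambda(x')}\,\frac{dx'}{x'-x}.$$
Its singularities at the points $p$ are $O(|x-p|^{-1/4})$, hence removable. Thus $f$ is entire, and it is $O(|B|)$ at infinity.

By Lemma 3, $\sqrt w\,|\Lambda|\lesssim1$ on $\mathbf R$, and the density is $O(|q|k^*)$. The Cauchy integral is bounded from $L_2$ of a vertical line to $L_2(\mathbf R)$. So (27) gives $\|\sqrt w(f-f_0)\|^2\lesssim\varepsilon^2k(z,z)$. Hence $f\in\mathcal E$, and $\sqrt wf$ approximates $\psi_z$ as required. $\square$

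**Lemma 7.** We have $Z_j-Z_j^0=O(t^{-17/16})$.

**Proof.** Let $|\operatorname{Re}z-z_j|\le g_j/8$, and put $\vartheta=2\arg\gamma(z)$ and $\ell=\gamma'(z)/\gamma(z)$. With $k=k(\cdot,z)$, (25) and the residue theorem give
$$\oint r|k|^2|dx|=-\partial_1k(z,z),\qquad\oint b|k|^2|dx|=\frac{\ell\cos\vartheta}{2\pi},$$
$$2\int_\Sigma k_+k_-=\frac{\bar\ell}{2\pi},\qquad2\int_\Sigma b^2k_+k_-=\frac{\ell\cos2\vartheta}{2\pi}.$$
By Lemma 6, $\varphi$ is within $O(\varepsilon)$ of a unimodular multiple of $\psi_z/\sqrt{k(z,z)}$. Also $\tilde K(\zeta,z)=k(\zeta,z)+O(\varepsilon k(z,z))$ for $|\zeta-z|\le g_j/8$, and this can be differentiated by Cauchy's inequality.

Substitute in (18), writing $r=(1-b)/2i\eta$ and using $\cos^2\vartheta-\cos2\vartheta=\sin^2\vartheta$. The result is
$$F=O(\varepsilon/t+\varepsilon/|\eta|),\qquad C=C_0+O(\varepsilon/\eta^2).\tag{28}$$
For $|\eta|\ge t$ we have $\tilde K(z,z)\gtrsim1/|\eta|$. With (26) this gives $F=O(1/|\eta|)$, as in Lemma 4. Therefore $X=F^2+C-C_0$ satisfies
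$$|X|\lesssim\min(\varepsilon t^{-2},\eta^{-2})\tag{29}$$
on the part of $L_j$ where $|\eta|\gtrsim t$.

To reach the axis, note that by (19) the jump of $X$ across the gap is $4\pi iW_0\,w(z_j)K(z,z)$. By (26) and (16), this is analytic and $O(e^{-ct})$ in a disc about $z_j$ of radius $\asymp t$. So $X$ continues from either half of the disc to the whole disc, where it remains $O(\varepsilon/\eta^2)$. The mean value inequality for $\log|X|$ gives (29) near the center as well. Hence
$$\int_{L_j}|X/W_0|\,|dz|\lesssim\varepsilon^{1/2}/t=t^{-17/16}.$$

Finally, apply the mean value inequality to $\log K(z,\bar z)$ on circles of radius $1$. By (26) and (15) it gives $P(x,x)\le\exp(2u-V+O(\sqrt t))$. Between $x_j$ and $z_j$ this is $O(e^{-ct})$. $\square$

The next lemma is not needed until Section VI.

**Lemma 8.** Let $x_l=sx_l^0$, and let $n/s$ tend to a point of $\mathcal R$ whose $j$'th coordinate is zero. Then $\mathbf P_{v(n)}(N_j=n_j)\to1$.

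**Proof.** The preceding estimates apply, with $t=s$, at both gaps in $J_j$. By (28), the rational function $T-W_0^2$ is $O(\varepsilon/s)$ on a disc of radius $\asymp s$. Its poles are at mutual distance $\asymp s$, so its residues are $O(\varepsilon)$. Then (24) and (29) give
$$\int_{z_{j-1}}^{z_j}P(x,x)\,dx=n_j+o(1).$$
The integral over the rest of $J_j$ is exponentially small.

Let $\chi$ equal $1$ on $[z_{j-1},z_j]$, vanish off $J_j$, and be linear in between. With $z=z_j+is$ we have $|\chi(x)-\chi(y)|\lesssim s|r(x)-r(y)|$. By (21), the sum of $\chi$ over the process has variance
$$\frac12\iint(\chi(x)-\chi(y))^2P(x,y)^2\lesssim\int_{J_j}|\varphi|^2\lesssim\varepsilon^2+\sqrt{|\Sigma_j|/s}.$$
This tends to zero, since $|\Sigma_j|^2\lesssim sn_j$ by (15). The sum equals the integer $N_j$ with probability tending to $1$. $\square$

## V. Demonstration of (13)

For an admissible staircase put $\rho=\log(De^{v\cdot\nu}/\mathcal M)$. We must show that $\rho\to0$. Since $(\log\alpha)'=-1/(6\sigma)+O(\sigma^{-3})$, Lemmas 5 and 7 give
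$$|\dot\rho|\lesssim t^{-17/16}\sum|\dot\sigma_j|\tag{30}$$
for large $t$, provided that only jumps with $|\sigma_j|\ge t/\kappa$ are varied.

*Reduction to bounded heights:*

Start from the staircase of $n$, with $n/s$ in a compact subset of $\mathcal R$. List its distinct heights, including $0$, in increasing order. Replace each difference of consecutive heights by its minimum with $t$, keeping the height $0$ and all the widths fixed.

The new jumps keep their signs, and $\min(|\sigma_j|,t)\le|\sigma_j(t)|\le Mt$. So the new staircase is admissible at scale $t$, for a fixed $\kappa$. Moreover $|\dot\sigma_j|\le M$, and $\sigma_j(t)$ varies only when $|\sigma_j(t)|\ge t$. When $t$ is a large multiple of $s$ the staircase is the original one. By (30), decreasing $t$ to a large fixed number $A$ changes $\rho$ by $O(A^{-1/16})$.

*Separation of the jumps:*

Consider any sequence of staircases admissible at the fixed scale $A$, with $s\to\infty$. Suppose that the $\sigma_j$ converge, and that each width is either constant or tends to infinity. The gaps then form clusters whose mutual distances tend to infinity. A cluster is either one gap, or the two gaps flanking a step of constant width $n$.

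We claim that $\rho$ converges to a sum of one term for each cluster. The term is $\varrho(\sigma)$ for one gap and $\varrho_n(\sigma,\sigma')$ for two, where these are universal functions of the limiting jumps.

For the factors $\tau\prod\alpha\prod\beta$ this follows from (5)–(7). Indeed, near each cluster $G'$ converges to the derivative of the map onto the staircase having only the vertical sides of that cluster.

For the remaining part of $\rho$, multiply all heights by $\lambda\in(0,1]$. By (22),
$$\log D+\mathcal I+v\cdot\nu=-\int_0^1\sum_j\sigma_jZ_j\,d\lambda.$$
Translate $x_j$ to the origin. Then $w$ converges boundedly, almost everywhere, to a weight having only the jumps of that cluster. The compressions of $w$ to $\mathcal E$ converge strongly, and so do their inverses. Hence $K$, $W$ and $C$ converge. The limits of $P$, $W$ and $C$ depend only on the cluster, because a constant factor in $w$ does not affect them.

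To pass to the limit in the integrals we need bounds, which may depend on $A$. On $L_j$ we have $|W_0|\asymp1$. For $|\eta|\ge1$, Lemma 4 gives $F^2+C=O(\eta^{-2})$. For $|\eta|\le1$ we use
$$F^2+C=T+W_0^2-2W_0W.$$
Here $T$ is bounded, since $|H_l|\lesssim g_l\lesssim|z-x_l|$, and $W=O(\log(2/|\eta|))$. These bounds are uniform in $\lambda$ and $s$, so dominated convergence proves the claim. A jump tending to zero contributes nothing.

*Evaluation of $\varrho$:*

Take $M=1$, $J_1=(-R,R)$, $v>0$, and let the band be $[-kR,kR]$. In terms of the complete elliptic integrals of modulus $k$, (5) gives
$$\pi\nu=2R\big(\mathsf E-(1-k^2)\mathsf K\big),\qquad v=2R\big(\mathsf E'-k^2\mathsf K'\big).\tag{31}$$
For bounded $v=2\pi y$ and $R\to\infty$, the expansions at $k=1$ give
$$\pi\nu=2R-2y\log(4R/y)-2y+o(1).$$
For fixed $R$ we have $d(\mathcal I+v\nu)=\nu\,dv$, so
$$\mathcal I+v\nu=2Rv/\pi-2y^2\log(4R/y)-3y^2+o(1).$$
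Also $\tau\beta(\nu)\to1$. Thus (4) says that $\rho\to0$, that is, $\varrho(v)+\varrho(-v)=0$. Reflecting the line shows that $\varrho$ is even. Hence $\varrho=0$.

*Evaluation of $\varrho_n$:*

The number $\varrho_n(v,-v)$ is the value of $\rho$ for a single step of width $n$ and height $v$. Fix $n$ and let $v\to\infty$. For bounded $\nu$, expanding (31) at $k=0$ gives $v=2R-\nu\log(8R/\nu)-\nu+o(1)$. Hence
$$\mathcal I(n)=\tfrac12R^2-2Rn+\tfrac12n^2\log(8R/n)+\tfrac34n^2+o(1).$$
From (6) and (7), $\tau\,\alpha(v)^2\sim2^{1/12}e^{4\zeta'(-1)}R^{-1/4}$. Therefore, by (2) and (3),
$$\mathcal M(n)\sim E(0)\,\frac{\mathcal G(1+n)\,e^{2Rn}}{(2\pi)^{n/2}(8R)^{n^2/2}}\sim E(0)\prod_{l<n}\frac1{1-\lambda_l}.$$

On the other hand,
$$D(v)=E(0)\prod_{l\ge0}\Big(1+\frac{e^{-v}\lambda_l}{1-\lambda_l}\Big).$$
For fixed $l$ the fraction is of order $R^{\,n-l-1/2}$. Since $\sum\lambda_l=2R/\pi$, the fractions with $l\ge n$ have sum $O(R^{-1/2})$. Thus $D(v)\sim e^{-vn}\mathcal M(n)$, and so $\varrho_n(v,-v)\to0$ as $v\to\infty$.

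Now let $\sigma$ and $-\sigma'$ lie in $[A/\kappa,\kappa A]$. Take three steps of widths $n,[s],[s]$, with jumps
$$\sigma,\quad\sigma',\quad3\kappa A,\quad-\sigma-\sigma'-3\kappa A.$$
Move $(\sigma,\sigma')$ linearly to $(A,-A)$. All four jumps stay of order $A$, so (30) applies. Letting $s\to\infty$ gives
$$\varrho_n(\sigma,\sigma')=\varrho_n(A,-A)+O(A^{-1/16}).$$

*Conclusion:*

It suffices to prove (13) along sequences on which each $n_j$ is constant or tends to infinity. For these we have shown that
$$\limsup|\rho|\le O(A^{-1/16})+\sum_{n_j\ \rm constant}|\varrho_{n_j}(A,-A)|.$$
Letting $A\to\infty$ proves (13).

## VI. Demonstration of (10)

From now on $x_j=sx_j^0$. It suffices to work along a sequence on which $\nu/s\to\nu^*\in\mathcal R$, and we pass to subsequences freely.

Call a step *vanishing* if $\nu_j^*=0$. The other steps, including the infinite ones, are separated by *junctions*. A junction is either one vertical side, or a vanishing step together with its two sides. It is *thin* if it is one side with $\sigma=o(s)$. Assign to the $l$'th junction the number
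$$\Lambda_l=\frac1{2\pi^2}\log\frac s{1+|\sigma|}\ \text{ if it is thin},\qquad\Lambda_l=1\ \text{ otherwise}.$$

Vectors $\xi$ and $k$ will now have components only for the finite nonvanishing steps. Let $\Gamma^\flat(\xi)$ be the minimum of $\Gamma$ over the remaining components. On such vectors $Q$ is the inverse of $\Gamma^\flat$.

Let $\Delta_l\xi$ be the increment of $\xi$ across the $l$'th junction. Omit one increment with smallest $\Lambda_l$ and use the others as coordinates. This change of variables is unimodular, and we use the dual coordinates for $k$. Write $\xi=(\xi',\xi'')$, where $\xi''$ belongs to the thin junctions, and put
$$\Gamma''(\xi'')=\sum_{\rm thin}\Lambda_l(\Delta_l\xi)^2.$$

**Lemma 9.** (a) There is a fixed positive definite form $\Gamma'$ such that $\Gamma^\flat=(1+o(1))(\Gamma'\oplus\Gamma'')$. If $Q'$ is its inverse and $\theta'=\sum e^{-Q'(k')/2}$, then $\theta(\nu)\sim\theta'\det(2\pi\Gamma'')^{1/2}$.

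(b) Let $|k|\le\log^2s$, and let $\xi$ consist of the nonvanishing steps' components of $v(\nu)-v(\nu+k)$. Then, uniformly, $\theta(\nu+k)\sim\theta(\nu)$ and
$$Q(k-\Gamma^\flat\xi)=o(1+Q(k)),\qquad
\frac{\mathcal M(\nu+k)}{\mathcal M(\nu)}=e^{v\cdot k-Q(k)/2+o(1+Q(k))}.\tag{32}$$

**Proof.** (a) Around a thin junction take the annulus with inner radius a large multiple of $1+|\sigma|$ and outer radius $cs$. By Schwarz's inequality on semicircles, it contributes at least $(\Lambda_l-O(1))(\Delta_l\xi)^2$ to (9). A function linear in the angle attains this, and can be completed with energy $O(|\xi|^2)$. So $\Gamma^\flat-\Gamma''$ is a bounded form.

Now restrict to $\xi$ with no increment at the thin junctions, and rescale by $s$. Then $\Gamma^\flat$ converges to the capacitance form $\Gamma'$ of the limiting bands. The lower bound follows from weak compactness. The upper bound follows from the density, in the Dirichlet norm, of functions constant near the finitely many limits of end-points. Since $\Lambda_l\to\infty$ at thin junctions, the first assertion follows.

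In $\theta$, the terms with zero components at the vanishing steps therefore have the stated asymptotics. The vanishing bands have length $o(s)$, so their block of $\Gamma$ tends to zero. Since a Gaussian lattice sum is largest when centered, the other terms are negligible in comparison.

(b) Let $\Gamma_0$ be the form (9) for the whole bands. Suppose first that no $\sigma_j$ is zero. If the staircase varies with the $x_j$ fixed, the variation of $u$ is bounded and harmonic in $\Omega$, and equals $dv_j/2$ on $\Sigma_j$. Computing its fluxes gives $d\nu=-\Gamma_0\,dv$. This also supplies the nondegeneracy needed to apply the implicit function theorem. With the vanishing widths fixed, it becomes $dk=\Gamma_0^\flat\,d\xi$.

We integrate along the segment from $0$ to $\xi$. Since $\xi=o(s)$, strict convexity of $\mathcal I$ shows that its points correspond to widths $\nu+o(s)$. The argument for (a) applies to $\Gamma_0$, with $|\sigma|$ in place of $1+|\sigma|$. It gives $\Gamma_0^\flat\ge c$, whence $|\xi|\lesssim\log^2s$. Consequently each $\Lambda_l$ changes by a factor $1+o(1)$, and so does $\theta$. On the segment,
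$$\Gamma_0^\flat=(1+o(1))\,\Gamma^\flat+\frac1{2\pi^2}\sum_{\rm thin}\log^+\frac1{|\sigma|}\ \Delta_l^2.$$
The logarithm is integrable in $\sigma$. So the last sum contributes to $k$ only bounded multiples of the thin $\Delta_l$, and $Q(\Delta_l)\to0$. This proves the first part of (32). Segments on which some $\sigma_j$ vanishes identically are covered by continuity.

Integrating $\nabla\mathcal I=-v$ now gives
$$\mathcal I(\nu+k)-\mathcal I(\nu)+v\cdot k=\tfrac12Q(k)+o(1+Q(k)).\tag{33}$$
The factor $\tau$ is $s^{M/12}$ times a positive continuous function of $\nu/s$, so it changes by a factor $1+o(1)$. So do the $\beta$'s, and the $\alpha$'s with $|\sigma|\asymp s$. At a thin junction $\sigma$ changes by $o(1+Q(k)^{1/2})$, and $(\log\alpha)'$ is bounded. This proves the second part. $\square$

Now let $\nu=n$ and $v=v(n)$. Since $E(n)=D(v)e^{v\cdot n}\,\mathbf P_v(N=n)$, formula (13) reduces (10) to
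$$\mathbf P_v(N=n)\sim1/\theta(n).\tag{34}$$

*The limiting distribution:*

Let $\mathcal A$ be the event that $N_j=n_j$ for all vanishing steps. Let $k$ be an integer vector with $Q(k)$ bounded, and take $\xi$ as in Lemma 9. By Lemma 8, the probability of $\mathcal A$ tends to $1$ under both $\mathbf P_v$ and $\mathbf P_{v(n+k)}$. So (13) and (32) give
$$\mathbf E_v\big[e^{\xi\cdot(N-n)};\mathcal A\big]\sim e^{-v(n+k)\cdot k}\,\frac{\mathcal M(n+k)}{\mathcal M(n)}\sim e^{Q(k)/2}.\tag{35}$$

Let $(X',X'')$ be the coordinates of $N-n$, and put $\Xi=\Gamma''^{-1/2}X''$. Given an integer vector $k'$ and a real vector $\omega$, we can choose integer vectors $k''$ with $\Gamma''^{-1/2}k''\to\omega$. By (32),
$$(\xi',\ \Gamma''^{1/2}\xi'')\to(Q'k',\ \omega).$$
The convex hull of these limit points is the whole space. So (35) shows that all exponential moments of $(X',\Xi)$ are bounded on $\mathcal A$, and that every weak limit satisfies
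$$\mathbf E\,e^{X'\cdot Q'k'+\omega\cdot\Xi}=e^{Q'(k')/2+|\omega|^2/2}.$$
For such a limit, and integer vectors $l$, put
$$c_l=e^{Q'(l)/2-|\omega|^2/2}\,\mathbf E[e^{\omega\cdot\Xi};X'=l].$$
The identity becomes
$$\sum_lc_l\,e^{-Q'(k'-l)/2}=1\qquad\text{for all integer vectors }k'.$$
The $c_l$ are nonnegative, and hence at most $1$. By Poisson summation, the Fourier series with coefficients $e^{-Q'(l)/2}$ is strictly positive. Wiener's lemma then shows that the convolution is invertible on bounded sequences. Therefore $c_l=1/\theta'$.

Thus in the limit $X'$ has the law $e^{-Q'(l)/2}/\theta'$, and $\Xi$ is an independent standard Gaussian vector.

*The local limit:*

Let $f=\xi_j$ on $J_j$ and $f=0$ elsewhere, where now all $M$ components are allowed. Since $P$ is a projection,
$$|\mathbf E_v\,e^{i\xi\cdot N}|^2=\det\big(I-Pe^{-if}(I-P)e^{if}P\big)\le\exp\big(-\|(I-P)e^{if}P\|_2^2\big).$$
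The squared Hilbert–Schmidt norm is the sum of the variances of $\sum(\cos\xi_j-1)N_j$ and $\sum(\sin\xi_j)N_j$.

By the weak convergence just proved, the variance of any combination of the $N_j$ is at least a constant times $\Gamma^\flat$ of its coefficients. Hence
$$|\mathbf E_v\,e^{i\xi\cdot N}|\le\exp\Big(-c\sum_{\rm thin}\Lambda_l\,|e^{i\Delta_l\xi}-1|^2\Big).$$
Write $\mathbf P_v(N=n)$ as a Fourier integral over the $M$-torus, and rescale $\xi''$ by $\Gamma''^{1/2}$. The last bound permits dominated convergence, and we obtain
$$\mathbf P_v(N=n)\sim\frac1{\theta'\det(2\pi\Gamma'')^{1/2}}.$$
By Lemma 9(a) this is (34), and (10) is proved.

## VII. Demonstration of (11)

We first show that for every $n$,
$$E(n)\le e^{-\mathcal I(n)}.\tag{36}$$
The Toeplitz determinants of a positive symbol, divided by the powers of its geometric mean, increase to the strong Szegő limit [21]. In the scaling limit which gives the sine process this becomes
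$$\mathbf E\,e^{-\sum f}\le\exp\Big(-\frac1\pi\int f+\frac1{8\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy\Big)$$
for real, continuous, compactly supported $f$.

Take $f=2u$. The exponent is then $-2a+\mathcal I(n)$. On the event $N=n$ we have $\sum f\le v\cdot n=2a-2\mathcal I(n)$, and (36) follows.

The left side of (11) is the sum of $E(\nu+k)e^{-v\cdot k}$ over those $k$ which vanish on $S$ and for which $\nu+k$ is a nonnegative integer vector. By hypothesis every vanishing step belongs to $S$. For $|k|\le\log^2s$, (10) and Lemma 9(b) show that the term equals
$$\frac{\mathcal M(\nu)}{\theta(\nu)}\,e^{-Q(k)/2+o(1+Q(k))}.$$
Since $|k|^2/\log s\lesssim Q(k)\lesssim|k|^2$, these terms add up to the right side of (11), which is at least $e^{-\mathcal I(\nu)}s^{-O(1)}$.

The left side of (33) is convex in $k$ and vanishes at $0$. It is $\gtrsim\log^3s$ when $|k|=\log^2s$, and therefore $\gtrsim|k|\log s$ beyond. By (36) the remaining terms are negligible. This proves (11).

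It remains to verify the statement in the introduction about a union of intervals. Let $M=2m-1$, and fix $\nu_j=n_j\le|J_j|/\pi$ for odd $j$. Choose the even widths to minimize $\mathcal I$. A minimum exists because $\mathcal I$ is strictly convex, nonnegative, and zero at $\nu_j=|J_j|/\pi$. At the minimum $v_j\le0$ for even $j$, with equality if $\nu_j>0$.

We claim that $h\ge0$. A negative minimum of $h$ would be attained on $\mathbf R$. Since $u$ is strictly concave on real intervals free of $\mu$, it would be attained on a band of positive mass, whose index $j$ must then be odd. As $h\le v_j/2$ on $J_j$, the minimum would be attained on all of $J_j$. Hopf's lemma would make the density of $\mu$ exceed $1/\pi$ there, contrary to $n_j\le|J_j|/\pi$.

It follows that on each even interval $h=0$, so $v_j=0$ and $\nu_j\ge|J_j|/\pi$. If $n_j=0$ for an odd $j$, strict concavity gives $v_j>0$. Thus $\nu$ is regular. The argument applies equally to real $n_j$, and the minimizer depends continuously on them. So the vectors $\nu/s$ fill a compact set of the kind required for (11).
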